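# Optimal Stretch for Sparse Multiple-Edge-Fault-Tolerant Approximate Shortest-Path Trees

Claude

*Autonomous unpublished manuscript*

**Abstract.** Given an undirected graph with $n$ vertices, positive real weights and a source $s$, an *$f$-edge-fault-tolerant $\sigma$-approximate shortest-path tree* ($f$-EFT $\sigma$-ASPT) is a subgraph that preserves all distances from $s$, up to a factor $\sigma$, after any $f$ edges fail. With $n^{1+1/k}$ edges, the best stretch known so far was $\min\{2f+1,O(k)\}$, while no lower bound went beyond 3. We show that, for many failures, the correct stretch is $\Theta(\log k)$.

Every graph has an $f$-EFT $O(\log k)$-ASPT of size $O(n^{1+1/k})$ whenever $f\log n\le n^{1/(3k)}$. For every $f$ and every fixed $\varepsilon>0$, it also has one of stretch $O(\log\log n)$ and size $O(f^{1+\varepsilon}n\log^\varepsilon n)$. Conversely, for $f\ge\log^2 n$ we prove an unconditional $\Omega(\log k)$ lower bound, which extends from subgraphs to arbitrary data structures. In particular, constant stretch is impossible in size $n\cdot\mathrm{poly}(f,\log n)$.

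## 1 Introduction

Let $G$ be an undirected graph with $n$ vertices, positive real edge weights $w$, and a source $s$. A shortest-path tree stores all distances from $s$ with $n-1$ edges, but a single failure can disconnect it. Preserving the distances exactly under failures may require the whole graph, so one settles for an approximation.

Call a set of at most $f$ edges a *fault set*. A subgraph $H$ is an *$f$-EFT $\sigma$-ASPT* if
$$d_{H-F}(s,t)\le\sigma\, d_{G-F}(s,t)$$
for every fault set $F$ and every vertex $t$. The corresponding data structure, an *$f$-EFT $\sigma$-single-source distance oracle* (SSDO), receives $F$ and $t$ and returns a value between $d_{G-F}(s,t)$ and $\sigma\, d_{G-F}(s,t)$.

The basic question is which stretch $\sigma$ is possible with few edges. We answer it, up to constant factors, when the size may depend polynomially on $f$ and $f\ge\log^2 n$.

### 1.1 Related Work

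For one failure, stretch $1+\varepsilon$ is possible in near-linear size [3, 4, 6]. For two failures, Das and Gupta [12] gave a $(1+\varepsilon)$-SSDO of size $\widetilde O(n^{3/2})$.

For general $f$, Parter and Peleg [20] obtained size $O(fn)$ on unweighted graphs, with stretch $3(f+1)$ and an additive term $(f+1)\log n$. Bilò, Gualà, Leucci and Proietti [7], whose paper is our starting point, obtained size $O(fn)$ and stretch $2f+1$ on weighted graphs. Assuming Erdős' girth conjecture, they also showed that for $f\ge\log n$ every constant stretch below 3 requires $n^{1+\Omega(1)}$ edges.

For large $f$, the best option has been to ignore the source and take an all-pairs fault-tolerant spanner, with stretch $2k-1$ and size $O(fn^{1+1/k})$ [11]; see [8] for a better dependence on $f$. Thus, for $f=\log^2 n$ and size $n\cdot\mathrm{polylog}\,n$, the optimal stretch was only known to lie between 3 and $O(\log n/\log\log n)$.

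### 1.2 Our Results

Logarithms are in base 2, and $k^*=\max\{2,\ \log n/\log(f\log n)\}$. We prove the following.

- **An upper bound** (Theorem 11). For $2\le k\le\log n$ and every integer $\tau\ge1$, there is an $f$-EFT $O(\tau\log k)$-ASPT of size $O\big(fn\,(n^{1/k}f\log n)^{1/\tau}\big)$. The bound does not depend on the weights.
- **A lower bound** (Theorem 17). For $f\ge\log^2 n$ and $k\le\log n/(6\log\log n)$, subgraphs with $n^{1+1/k}$ edges have stretch $\Omega(\log k)$ in the worst case. So do oracles with $n^{1+1/k}$ bits, whatever their query time. No conjecture is assumed.

The table lists three consequences, with $0<\varepsilon\le 1$ fixed.

| Size | Stretch achieved | Lower bound for $f\ge\log^2 n$ |
|---|---|---|
| $O(n^{1+1/k})$, if $f\log n\le n^{1/(3k)}$ | $O(\log k)$ | $\Omega(\log k)$ |
| $O(f^{1+\varepsilon}n\log^\varepsilon n)$ | $O(\log k^*)$ | $\Omega(\log k^*)$ |
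| $O(fn)$ | $O(\log(f\log n)\cdot\log k^*)$ | $\Omega(\log k^*)$ |

The upper bounds follow by taking $(k,\tau)$ to be $(3k,1)$, $(k^*,\lceil2/\varepsilon\rceil)$ and $(k^*,\lceil\log(f\log n)\rceil)$. For $f=\log^c n$ with $c\ge2$, the optimal stretch in near-linear size is therefore $\Theta(\log\log n)$. For the same $f$, the size $O(fn)$ of [7] already allows stretch $O((\log\log n)^2)$.

Our upper bound is existential: the construction uses exhaustive search, and we have not optimized its large constants. A polynomial-time construction and a matching oracle with fast queries remain open. We also do not address the question in [7] about stretch close to 1 for constant $f$.

### 1.3 Other Related Work on Spanners and Oracles

Haeupler, Long, Roeyskoe and Saranurak [17] gave all-pairs oracles with stretch $O(k^4)$, size $\widetilde O(f^4n^{1+1/k})$ and fast queries. For unweighted graphs, Parter, Popova and Tzalik [21] gave vertex-fault-tolerant spanners of size $\mathrm{poly}(f)\,n^{1+1/k}$, with stretch $O(k^\varepsilon)$ and an additive term $O(k)$. All-pairs structures cannot have purely multiplicative stretch $o(k)$, because of dense graphs of high girth.

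We use several earlier ideas.

- Shortcutting between the first and last clustered vertices of a path comes from near-additive spanners [5, 14, 22].
- Repeatedly removing small cuts, and counting them by a girth argument, comes from length-constrained expander decompositions [9, 16].
- Sampling away the blocking sets of a greedy algorithm is due to Bodwin and Patel [10].
- Viewing a damaged tree as a few intervals is standard in connectivity oracles [13], and our contraction of intervals is in the spirit of Marcus and Tardos [19].
- Lemma 18 adapts the missing spanners of Kogan and Parter [18] and of Elkin and Shabat [15].
- The lower bound uses the binary selection tree of [7] inside a recursion reminiscent of [1].

## 2 An $f$-EFT $O(\log k)$-ASPT

Throughout, $2\le k\le\log n$. We may assume $f\le n$, since otherwise $G$ has size $O(fn)$. Put
$$\Delta=\lceil n^{1/k}(f\log n)^{c_0}\rceil,\qquad \kappa=2\lceil\log_{3/2}k\rceil+2,\qquad K=\Delta^\kappa .$$
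The absolute constant $c_0$ is large enough that $\Delta$ exceeds each of the fixed polynomials in $f\log n$ with which we compare it. Auxiliary graphs may have parallel edges, but they have at most $n$ vertices and $n^2$ edges.

It is convenient to solve a more general problem. An *instance* is a graph with a set $E_0$ of *free* edges, which always belong to $H$ but can fail like any other edge. The remaining edges are *costly*, and their endpoints are *active*. Let $N$ be the number of active vertices. We aim for $N\Delta^{O(1)}$ costly edges.

Until Section 2.4 we work at a single scale. Edges have lengths $\ell\ge0$, every costly edge has length at least $1/h$ for some $h=(f\log n)^{O(1)}$, and only replacement paths of length at most 1 matter.

The construction has $O(\log k)$ levels. Each level selects a few bottleneck edges, which break a replacement path into blocks. Within a block, vertices with robustly large neighborhoods are connected at a cost proportional to the length of the block. Each level therefore adds $O(1)$ to the stretch.

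The difficulty is to keep these connections sparse. If a block is much shorter than the one containing it at the previous level, its neighborhood is known to be small and a girth argument applies. Otherwise we use a shortest-path forest rooted at $s$ and at earlier bottlenecks, which failures can break in only a few places.

### 2.1 Tools

The first two lemmas are proved in Section 3.

**Lemma 1.** *Consider a sequence of edges on $\nu$ vertices, each with a distinguished endpoint called its tail. Suppose that, for every edge $e$, the edges preceding $e$*

- *contain no path of at most $2\theta$ edges between the endpoints of $e$, and*
- *connect the tail of $e$ to at most $Y$ vertices by paths of at most $\theta$ edges.*

*Then there are at most $2Y^{1/\theta}\nu$ edges.*

Scan the costly edges by nondecreasing length, and keep an edge unless at most $2\theta$ kept edges already join its endpoints. Doing this $f+1$ times, each time on the leftover edges, gives the following.

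**Fact 2** ([2, 11]). *There is a set of $O(fN^{1+1/\theta})$ costly edges that contains, for every other costly edge $e$, $f+1$ edge-disjoint paths between the endpoints of $e$. Each path has at most $2\theta$ edges, none longer than $e$.*

A *system* consists of finitely many *points* on the real line, a partition of them into *cells* of consecutive points, and a sequence of edges between points. Every edge $e$ has a tail and fewer than $\Delta$ *dividers*, which are real numbers other than the points. An *$e$-walk* is a sequence of *moves* of two kinds:

- a *step* traverses an edge that precedes $e$;
- a *jump* goes between two points of a cell that no divider of $e$ separates.

The system is *$\lambda$-critical* if, for every $e$, no $e$-walk of at most $\lambda$ moves joins the endpoints of $e$. It is *$(\lambda,Y)$-critical* if, in addition, the $e$-walks of at most $\lambda$ moves from the tail of $e$ reach at most $Y$ cells.

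**Lemma 3.** *Consider a system with $\nu\le n$ points and $\chi$ cells.*

*(a) If it is $(165,Y)$-critical, it has at most $\Delta^3(K\nu+\chi Y^{1/16})$ edges.*

*(b) If it is $(830,Y)$-critical, and no $e$-walk made of at most $2\kappa$ steps and no jumps joins the endpoints of $e$, it has at most $\Delta^6(\nu+K\chi+\chi Y^{1/16})$ edges.*

Our systems come from rooted forests. We list the vertices in preorder, tree by tree, choose some of them as points, and let the trees define the cells. An edge set $D$ *induces* two dividers for each of its forest edges, placed around the subtree below that edge. If these dividers do not separate two points of a cell, the forest path between the points avoids $D$.

Fix the constants $\gamma=13\cdot165+4$ and $\Lambda=165\gamma$, and let $p=f\lceil3\gamma h\log n\rceil$.

**Lemma 4.** *Let $\rho\le1$, and suppose that $d_{G-D}(u,v)\le\gamma\rho$ whenever $|D|\le p$. Then there is a set $S$ of at most $\Delta$ costly edges, called a* link *between $u$ and $v$, such that $d_{(E_0\cup S)-F}(u,v)\le\gamma\rho$ for every fault set $F$.*

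*Proof.* A *candidate* is a set of at most $\gamma h$ costly edges. There are fewer than $2^{p/f}$ candidates. A candidate $S$ *serves* $F$ if $d_{(E_0\cup S)-F}(u,v)\le\gamma\rho$.

We claim that, in any nonempty family of fault sets, some candidate serves at least half. Otherwise, draw $p/f$ members independently. The expected number of candidates serving all of them is below 1, so for some draw there is none. But the union of the drawn sets has at most $p$ edges, so a path of length at most $\gamma\rho$ avoids it. The costly edges of that path form a candidate serving them all, a contradiction.

Applying the claim $O(f\log n)$ times serves every fault set. The union of the chosen candidates is the link. ∎

### 2.2 The Construction

If $N<K^8$, Fact 2 with $\theta=8\kappa$ already gives stretch $O(\log k)$ with $O(f\Delta N)$ costly edges. So assume $N\ge K^8$. Let
$$M_j=N^{2^{1-j}},\qquad p_j=2^jp,$$
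and let $r$ be the last index with $M_r\ge K^8$. Then $1\le r\le1+\log k$, $M_r<K^{16}$ and $4p_r<\Delta$.

We build edge sets $\emptyset=C_0\subseteq C_1\subseteq\dots\subseteq C_r$. The set $X_j$ consists of $s$ and the endpoints of $C_j$.

Let $B_C(v,\rho)$ be the set of active vertices within distance $\rho$ of $v$ in $G-C$. Define
$$\phi_j^C(v)=\min\{\rho:\ |B_{C\cup D}(v,\rho)|\ge M_j\text{ for all }D\text{ with }|D|\le p_j\},$$
or $\infty$ if there is no such $\rho$. Write $\phi_j=\phi_j^{C_j}$, and note that $\phi_0\equiv\infty$. If $\phi_i(v)>\rho$, there is a *witness*: a set $D$ with $|D|\le p_i$ and $|B_{C_i\cup D}(v,\rho)|<M_i$.

A *task* $(i,\rho)$ has a base level $i$ and a radius $\rho$, which is a power of $\Lambda$ in $[1/h,1]$. There are two types.

- In a *plain* task, the *eligible* vertices are the active $v$ with $\phi_i(v)>\Lambda\rho$. Its *forest* has no edges, so every vertex is a tree.
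- In a *rooted* task, an eligible vertex must also satisfy $d_{G-C_i}(v,X_i)\le\rho$. Its forest is a shortest-path forest of $G-C_i$ rooted at $X_i$, truncated at distance $3\rho$.

In both cases, forest paths avoid $C_i$ and have length at most $6\rho$. For an eligible $v$, fix a witness $D_v$ of $\phi_i(v)>\Lambda\rho$. The *tasks of level $j$* are the plain tasks with $i=j-1$ and the rooted tasks with $i<j$. There are fewer than $\Delta$ tasks overall.

**Algorithm 1.** Start with $H=E_0$. For $j=1,\dots,r$, perform steps 1–3. Then perform step 4.

1. **Cut.** Set $C=C_{j-1}$. Call $v$ *heavy* for a task $(i,\rho)$ of level $j$ if it is eligible and $\phi_j^C(v)\le2\rho$. Repeat the following while possible. Find such a task, heavy vertices $v,v'$, and a set $D'$ of at most $p_{j-1}$ edges with
$$d_{G-C}(v,v')\le9\rho\quad\text{and}\quad d_{G-C_i-D'}(v,v')>\gamma\rho,$$
and add $D'\cup D_v$ to $C$. Every iteration enlarges $C$. Let $C_j$ be the final set, and add it to $H$.

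2. **Link.** For each task $(i,\rho)$ of level $j$, add its forest to $H$. Choose a maximal set of heavy vertices, the *centers*, at pairwise distance more than $4\rho$ in $G-C_j$. Add a link from each heavy vertex to a center within distance $4\rho$. Then scan the pairs $c,c'$ of centers with $d_{G-C_j}(c,c')\le9\rho$, and add a link between them if $d_{H-F}(c,c')>\Lambda\rho$ for some fault set $F$.

3. **Smooth.** For each active $u$, add to $H$ the $p_j+1$ edges $uv$ of $G-C_j$ with the smallest values of $\ell(uv)+\phi_j(v)$, or all its edges if there are fewer.

4. **Finish.** Add the forests of all rooted tasks with $i\le r$, and let $\theta=16\kappa$. Call a costly edge $e=uv\notin C_r$ with $\ell(e)\le1$ *tame* if
   - (i) $\phi_r(u)>2\theta\ell(e)$, or
   - (ii) $u$ and $v$ are eligible for a rooted task $(i,\rho)$ with $i\le r$ and $\ell(e)\le\rho\le2\theta\ell(e)$.

   Scan the tame edges, and add $e$ if $d_{H-F}(u,v)>2\Lambda\theta\ell(e)$ for some fault set $F\not\ni e$.

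When step 1 stops, any two heavy vertices of a task $(i,\rho)$ satisfy
$$d_{G-C_j}(v,v')\le9\rho\ \Longrightarrow\ d_{G-C_i-D}(v,v')\le\gamma\rho\quad\text{for all }|D|\le p_{j-1}.\tag{1}$$
Hence the links in step 2 exist, by Lemma 4.

### 2.3 Size and Stretch

**Lemma 5.** *For every $j$, $|X_j|\le1+2|C_j|\le N/\sqrt{M_j}$.*

*Proof.* We use induction on $j$, the case $j=0$ being immediate. Fix a task $(i,\rho)$ of level $j$.

First, a $(165,M_i)$-critical system on the forest of the task, with at most $N/M_j$ points, has at most
$$2\Delta^3NM_j^{-7/8}\tag{2}$$
edges. This follows from Lemma 3(a), since $K\le M_j^{1/8}$ and:

- for a plain task, $\chi\le N/M_j$ and $M_i^{1/16}=M_j^{1/8}$;
- for a rooted task, $\chi M_i^{1/16}\le NM_i^{-7/16}\le NM_j^{-7/8}$, by induction.

These bounds are linear in the number of points, so (2) also holds in expectation for a random system.

Suppose the task is used in $m$ iterations of step 1. Iteration $a$ has vertices $v_a,v_a'$ and adds a set $D_a$ of at most $p_{j-1}+p_i\le p_j$ edges. By heaviness, just after this iteration both $B_C(v_a,2\rho)$ and $B_C(v_a',2\rho)$ still have at least $M_j$ vertices. These two balls are disjoint and lie in the forest.

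Choose each active vertex of the forest as a point independently with probability $1/M_j$. With probability at least $1/3$, the two balls contain points $z_a$ and $z_a'$. In that case create an edge $e_a=z_az_a'$, with tail $z_a$ and the dividers induced by $D_a$. Order these edges by *decreasing* $a$.

A step of an $e_a$-walk uses some $e_b$ with $b>a$. It corresponds to a walk through $z_b,v_b,v_b',z_b'$ of length at most $13\rho$. This walk avoids $C_i\cup D_a$, which was already in $C$ at iteration $b$. A jump corresponds to a path of length at most $6\rho$ avoiding the same set.

An $e_a$-walk of at most 165 moves from $z_a$ to $z_a'$ would thus give $d_{G-C_i-D_a}(v_a,v_a')\le\gamma\rho$, contrary to the choice of $D_a$. Moreover, every point reachable from $z_a$ in 165 moves lies in $B_{C_i\cup D_a}(v_a,\Lambda\rho)$. This ball has fewer than $M_i$ vertices, because $D_a$ contains the witness of $v_a$. So the system is $(165,M_i)$-critical, and (2) gives $m\le6\Delta^3NM_j^{-7/8}$.

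Summing over the tasks, and using $\sqrt{M_{j-1}}=M_j$ and $M_j^{3/8}\ge K^3\ge13\Delta^5$, we get
$$1+2|C_j|\le N/M_j+12\Delta^5NM_j^{-7/8}\le N/\sqrt{M_j}.\qquad∎$$

**Lemma 6.** *Step 2 adds $N\Delta^{O(1)}$ costly edges. Afterwards, if $v,v'$ are heavy for a task $(i,\rho)$ of level $j$ and $d_{G-C_j}(v,v')\le\rho$, then $d_{H-F}(v,v')\le2\Lambda\rho$ for every fault set $F$.*

*Proof.* The centers linked to $v$ and $v'$ are within distance $9\rho$ in $G-C_j$. Hence $d_{H-F}(v,v')\le(2\gamma+\Lambda)\rho\le2\Lambda\rho$.

A forest has at most $N$ costly edges, and at most $N$ links join heavy vertices to their centers. It remains to count the linked pairs of centers. The balls $B_{C_j}(c,2\rho)$ around the centers are disjoint, so there are at most $N/M_j$ centers.

Form a system with the centers as points and the linked pairs as edges, in order of insertion. If $e=cc'$ was inserted because of $F$, give it the tail $c$ and the dividers induced by $F\cup D_c$.

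Each move of an $e$-walk corresponds to a path of length at most $\gamma\rho$ in $H-F$, as it was before $e$ was inserted. So 165 moves cannot join $c$ to $c'$. By (1), each move also corresponds to a path of length at most $\gamma\rho$ in $G-C_i-D_c$. So 165 moves from $c$ reach fewer than $M_i$ points. The system is $(165,M_i)$-critical, and (2) applies. ∎

**Lemma 7.** *If $uv\notin H$, then $\phi_j(u)\le\ell(uv)+\phi_j(v)$ for every $1\le j\le r$.*

*Proof.* The edge is costly and is not in $C_j$. So step 3 chose $p_j+1$ edges $uv'$ with $\ell(uv')+\phi_j(v')\le\ell(uv)+\phi_j(v)$. Any set $D$ of at most $p_j$ edges misses one of them. For that edge, $B_{C_j\cup D}(u,\ell(uv')+\phi_j(v'))$ contains $B_{C_j\cup D}(v',\phi_j(v'))$. ∎

**Lemma 8.** *Step 4 adds $N\Delta^{O(1)}$ costly edges.*

*Proof.* Split the tame edges added by the scan into fewer than $\Delta$ groups. Within a group, lengths differ by a factor of at most 2, and either all edges satisfy (i) or all satisfy (ii) for the same task.

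For an edge $e=uv$, let $F_e$ be the fault set that caused its insertion. Let $D_e$ be a witness of $\phi_r(u)>2\theta\ell(e)$ in case (i), and let $D_e=D_u$ in case (ii).

Sample each edge of the group with probability $1/\Delta$. Retain a sampled edge $e$ if no other edge of $F_e\cup D_e$ was sampled. For some outcome, at least a $1/(3\Delta)$ fraction of the group is retained. Order the retained edges by insertion, with tails $u$. The retained edges preceding $e$ avoid $C_r\cup F_e\cup D_e$ and have length at most $2\ell(e)$.

In case (i), Lemma 1 applies with $Y=M_r<\Delta^\theta$. At most $2\Delta N$ edges are retained.

In case (ii), take the eligible vertices as points, and give $e$ the dividers induced by $F_e\cup D_e$. Every move has length at most $6\rho$, so 830 moves have total length at most $\Lambda\rho\le2\Lambda\theta\ell(e)$. The choices of $F_e$ and $D_e$ make the system $(830,M_i)$-critical. Also, $2\kappa$ steps have length at most $4\kappa\ell(e)$, so they cannot join $u$ to $v$. Since $\chi\le N/\sqrt{M_i}$ and $K\le\sqrt{M_i}$, Lemma 3(b) shows that at most $3\Delta^6N$ edges are retained. ∎

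We can now bound the stretch.

**Proposition 9.** *The graph $H$ has $N\Delta^{O(1)}$ costly edges. If $F$ is a fault set and $d_{G-F}(s,t)\le1$, then $d_{H-F}(s,t)=O(\log k)$.*

*Proof.* The size follows from Lemmas 5, 6 and 8, as step 3 adds at most $N\Delta$ edges per level.

Let $P$ be a shortest $s$–$t$ path in $G-F$. A *run* is a maximal nonempty subpath of $P$ whose edges are not in $H$. A *$j$-block* is a component of $P-C_j$ that contains a run. Every run lies in one $j$-block for each $j$, and every $j$-block starts at a vertex of $X_j$.

The *scale* of a block $Q$ is the least number $\delta\in\{1,\Lambda^{-2},\Lambda^{-4},\dots\}$ with $\delta\ge\ell(Q)$. Thus $1/h\le\delta\le\Lambda^2\ell(Q)$. A $j$-block is contained in blocks of scales $\delta_0\ge\delta_1\ge\dots\ge\delta_j$, the last being its own. For $j\ge1$, its *radius* is
$$\rho_j=\begin{cases}\Lambda\delta_j&\text{if }\delta_j<\delta_{j-1},\\ \delta_j&\text{if }\delta_j=\delta_{j-1}.\end{cases}$$

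Initially all runs are *live*. For $j=1,\dots,r$, process each $j$-block $Q$ as follows. A live run of $Q$ is *hit* if it contains a vertex with $\phi_j\le\rho_j$. If some run is hit, let $v$ be the first vertex of the first hit run, and $v'$ the last vertex of the last one. Declare $P[v,v']$ a *shortcut*, and let all runs inside it cease to be live.

A run that is still live after level $i\ge 1$ has $\phi_i>\rho_i$ at all its vertices. We claim that $v$ and $v'$ are eligible for a task of level $j$ and radius $\rho_j$.

- If $\delta_j<\delta_{j-1}$, they have $\phi_{j-1}>\delta_{j-1}\ge\Lambda^2\delta_j=\Lambda\rho_j$. They are eligible for the plain task $(j-1,\rho_j)$.
- Otherwise, let $i<j$ be the first index with $\delta_i=\delta_j$. Either $i=0$ or $\rho_i=\Lambda\delta_j$, so in both cases they have $\phi_i>\Lambda\rho_j$. Their $i$-block joins them to $X_i$ in $G-C_i$ within distance $\rho_j$. They are eligible for the rooted task $(i,\rho_j)$.

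Applying Lemma 7 along the two hit runs gives $\phi_j(v),\phi_j(v')\le\rho_j+\ell(Q)\le2\rho_j$. So both vertices are heavy, and Lemma 6 gives
$$d_{H-F}(v,v')\le2\Lambda\rho_j\le2\Lambda^4\ell(Q).$$
The $j$-blocks are disjoint, so the shortcuts of one level cost at most $2\Lambda^4\ell(P)$ in total.

Now consider an edge $e$ of a run that is live at the end, in an $r$-block of scale $\delta$. Its endpoints have $\phi_r>\delta$. As above, they are eligible for the rooted task $(i,\delta)$, where $i\le r$ is the first index with $\delta_i=\delta$. So $e$ is tame: by (i) if $2\theta\ell(e)\le\delta$, and by (ii) otherwise. Since $e\notin H$ and $e\notin F$, its endpoints are within distance $2\Lambda\theta\ell(e)$ in $H-F$.

Every shortcut begins and ends with a whole run that lies outside all earlier shortcuts. Hence any two shortcuts are nested or disjoint. Replace each maximal shortcut, and each edge of a live run, by a shortest path in $H-F$. The resulting $s$–$t$ walk has length at most $(1+2\Lambda^4r+2\Lambda\theta)\ell(P)=O(\log k)$. ∎

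### 2.4 Arbitrary Weights and the Dependence on $f$

Appendix A removes the restriction to one scale and proves the following.

**Proposition 10.** *Every instance with positive real weights has an $f$-EFT $O(\log k)$-ASPT with $N\Delta^{O(1)}$ costly edges.*

To lower the dependence on $f$, we first reduce the number of active vertices.

**Theorem 11.** *For $f\ge1$, $2\le k\le\log n$ and every integer $\tau\ge1$, every $n$-vertex undirected graph with positive real weights has an $f$-EFT $O(\tau\log k)$-ASPT of size $O\big(fn\,(n^{1/k}f\log n)^{1/\tau}\big)$.*

*Proof.* Choose an absolute integer constant $c$ such that Proposition 10 uses at most $NM$ costly edges, where $M=(n^{1/k}f\log n)^c$. Let $\theta=c\tau$.

A *layer* $L$ of an edge set is built by scanning the set by nondecreasing weight. A vertex becomes *saturated* once at least $M$ vertices are within $\theta$ edges of it in $L$. An edge is *spanned* if at most $2\theta$ edges of the current $L$ join its endpoints. We add the edge unless it is spanned or both its endpoints are saturated. Lemma 1, with an unsaturated endpoint as the tail, gives $|L|\le2M^{1/\theta}n$.

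Consider the vertices in order of saturation, each with the set of vertices within $\theta$ edges of it at that moment. If the set of $v$ meets the set of an earlier center, let $z(v)$ be that center. Otherwise make $v$ a center and let $z(v)=v$. There are at most $n/M$ centers. If $v$ is saturated when $e$ is scanned, then $d_L(v,z(v))\le2\theta w(e)$.

Build layers $L_0,\dots,L_f$, each from the edges in no earlier layer, and let $E_0$ be their union. For each $i$, define an instance $G_i$ with free edges $E_0$. Every edge $e=uv\notin E_0$ that was not spanned in $L_i$ gives a costly edge $\hat e=z(u)z(v)$ of weight $(4\theta+1)w(e)$, using the centers of $L_i$. Loops are dropped.

Proposition 10 gives a subgraph $H_i$ of $G_i$ with at most $n$ costly edges. Let $H$ consist of $E_0$ and all edges $e$ such that $\hat e$ is in some $H_i$. It has the claimed size.

A fault set $F$ misses some layer $L_i$. Let $\hat F$ consist of $F\cap E_0$ and the edges $\hat e$ with $e\in F$. The endpoints of each edge $e$ of $G-F$ are within distance $(8\theta+1)w(e)$ in $G_i-\hat F$. Conversely, each edge of $H_i-\hat F$ corresponds to a walk in $H-F$ of no greater weight. The stretch is therefore $O(\theta\log k)$. ∎

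## 3 Counting the Edges of a Critical System

*Proof of Lemma 1.* The graph has no cycle of at most $2\theta+1$ edges, since the last edge of such a cycle would violate the first hypothesis. Let $d=\lfloor Y^{1/\theta}\rfloor+1$. If there are more than $d\nu$ edges, some subgraph has minimum degree at least $d+1$. Let $e$ be its last edge.

From the tail of $e$, there are at least $d^\theta>Y$ non-backtracking walks of $\theta$ edges in this subgraph that do not begin with $e$. By the girth bound, they avoid $e$ and have distinct endpoints. This contradicts the second hypothesis. ∎

Write $\|\Gamma\|$ for the number of edges of a system $\Gamma$. An *interval* is a set of consecutive points within one cell. Deleting points or edges preserves criticality. The next lemma splits the edges into local ones and ones that can be counted after contracting intervals.

**Lemma 12.** *Let $\Gamma$ be a system on $\nu$ points, partitioned into intervals. There are subsystems $\Gamma_1,\Gamma_2,\dots$, called pieces, and a system $\Gamma'$ such that:*

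1. *each piece lies in the union of two intervals, and the pieces have at most $\Delta\nu$ points in total;*
2. *the points of $\Gamma'$ are some of the intervals, grouped into cells as in $\Gamma$;*
3. *$\|\Gamma\|\le\sum_a\|\Gamma_a\|+\nu+3\Delta^2\|\Gamma'\|$;*
4. *if $\Gamma$ is $(5\lambda+5)$-critical, then $\Gamma'$ is $\lambda$-critical, and likewise with a parameter $Y$.*

*Proof.* Go through the edges in order. Each point *lists* the first $\Delta$ distinct intervals in which it acquires a neighbor. An edge is *local* if each endpoint lists the interval of the other. The local edges between two given intervals, possibly equal, form a piece together with their endpoints. Each point is in at most $\Delta$ pieces.

A nonlocal edge $e=uv$ has an endpoint, say $u$, with edges preceding $e$ into $\Delta$ distinct intervals. Assign $e$ to the other endpoint $v$. Discard the first edge assigned to each point, which removes at most $\nu$ edges.

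If $e$ remains, an earlier edge $u'v$ was assigned to $v$, and $u'$ has still earlier edges into $\Delta$ distinct intervals. So, using edges preceding $e$, the point $u$ reaches $\Delta$ intervals in one step and $v$ reaches $\Delta$ intervals in two steps.

The dividers of $e$ split fewer than $\Delta$ intervals. We can thus choose unsplit intervals $I(e)$ and $J(e)$ reached in this way from the tail and from the other endpoint, respectively. They are joined by a walk of four edges, consisting of $e$ and edges preceding it.

Sample each interval with probability $1/\Delta$. Retain $e$ if $I(e)$ and $J(e)$ are sampled and no interval split by $e$ is. This has probability at least $1/(3\Delta^2)$, so we may fix an outcome that retains at least this fraction of the remaining nonlocal edges.

The points of $\Gamma'$ are the sampled intervals, each placed at its leftmost point. A retained edge $e$ gives an edge $I(e)J(e)$, with tail $I(e)$ and the same dividers. The edges keep their order.

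No point of $\Gamma'$ is split by a retained edge $e$. Hence a jump of an $e$-walk in $\Gamma'$ can be simulated by one jump in $\Gamma$, and a step by one jump and four steps. Two more moves lead from the tail of $e$ into $I(e)$, and three more lead from $J(e)$ to the other endpoint. This proves item 4. ∎

**Lemma 13.** *A $10$-critical system with $\nu\le n$ points and at most two cells has at most $K\nu$ edges.*

*Proof.* We show by induction on $i$ that $\nu\le\Delta^{(3/2)^i}$ implies $\|\Gamma\|\le\Delta^{2i+2}\nu$. This suffices, since $n\le\Delta^k$. A 1-critical system has no loops or parallel edges, which settles the case $\nu\le\Delta$.

For $\nu>\Delta$, split the cells into at most $\sqrt\nu+2$ intervals of at most $\lceil\sqrt\nu\rceil$ points, and apply Lemma 12. The system $\Gamma'$ is 1-critical, so $\|\Gamma'\|\le(\sqrt\nu+2)^2/2\le\nu$. Each piece has at most two cells and at most $2\lceil\sqrt\nu\rceil\le\nu^{2/3}$ points. By induction,
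$$\|\Gamma\|\le\Delta^{2i}\cdot\Delta\nu+\nu+3\Delta^2\nu\le\Delta^{2i+2}\nu.\qquad∎$$

*Proof of Lemma 3.* (a) Apply Lemma 12 with the cells as intervals. By Lemma 13, the pieces have at most $\Delta K\nu$ edges in total. The system $\Gamma'$ is $(32,Y)$-critical and has at most $\chi$ points, each forming its own cell. Lemma 1 with $\theta=16$ gives $\|\Gamma'\|\le2\chi Y^{1/16}$. The claim follows from item 3 of Lemma 12.

(b) Split the cells into at most $\nu/K+\chi$ intervals of at most $K$ points, and apply Lemma 12. Each piece has at most $2K$ points. By Lemma 1 with $\theta=\kappa$, it has at most $2(2K)^{1/\kappa}\le4\Delta$ edges per point. The system $\Gamma'$ is $(165,Y)$-critical, so part (a) gives $\|\Gamma'\|\le\Delta^3(\nu+K\chi+\chi Y^{1/16})$. Again the claim follows from item 3. ∎

## 4 A Lower Bound for Structures and Oracles

Let $b\ge4$ be a power of two, and let $n_j=b^{3^j}$. We define *selectors* $A_j$, which have a root and $n_j$ leaves, and *connectors* $B_j$, which have two terminals.

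- $A_0$ is a complete binary tree with $b$ leaves.
- $B_j$ consists of two copies of $A_j$ and a bipartite graph $R_j$ between their leaves, chosen below. Its terminals are the two roots.
- $A_{j+1}$ starts with a complete binary tree with $n_j^2$ leaves. Each of these is identified with a terminal of a private copy of $B_j$, whose other terminal is the root of a private copy of $A_j$. The leaves of $A_{j+1}$ are the leaves of these last copies.

Tree edges have weight 0 for now. The edges in copies of the graphs $R_i$ are *hard* and have weight 1. By induction:

- the root of $A_j$ is at distance $(3^j-1)/2$ from its leaves;
- the terminals of $B_j$ are at distance $3^j$;
- $|V(A_j)|\le(3^{j+1}-1)n_j$, and so $|V(B_j)|\le2\cdot3^{j+1}n_j$.

**Lemma 14.** *$R_j$ can be chosen with at least $bn_j/4$ edges and maximum degree at most $8b$, so that $d_{B_j-e}(u,v)\ge3^{j-1}$ for each of its edges $e=uv$.*

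*Proof.* For $j=0$, take the complete bipartite graph. Let $j\ge1$.

Leaves of $A_{i+1}$ in different copies of $A_i$ are at distance at least $3^{i+1}-1$. For an integer $x\ge0$, choose $i$ with $3^i\le x+1<3^{i+1}$. Then at most $n_i\le b^{x+1}$ leaves of a selector are within distance $x$ of a given leaf.

Include each possible edge of $R_j$ independently with probability $b/n_j$, and put $g=3^{j-1}-1$. A *bypass* of $uv$ is a $u$–$v$ path of weight at most $g$ that avoids this edge. It alternates $m\ge1$ edges of $R_j$ with possibly empty subpaths inside the selectors, of weights $x_0,\dots,x_m$, where $m+\sum x_i\le g$.

There are fewer than $2^{g+1}$ such patterns. For each of them, the expected number of possible sequences of edges of $R_j$ is at most
$$b^{\sum(x_i+1)}\,n_j^{m-1}\,(b/n_j)^m\le b^{2g+1}/n_j .$$
Since $n_j=b^{3g+3}$, an included edge has a bypass with probability at most $1/2$. By Markov's inequality, one of its endpoints has at least $8b$ other edges with probability at most $1/4$. Delete all edges of these two kinds. In expectation, at least $bn_j/4$ edges remain. ∎

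A *route* in $B_j$ consists of an edge $uv$ of $R_j$ and routes from the two roots to $u$ and $v$. A route to a leaf of $A_0$ is its tree path. A route to a leaf of $A_{j+1}$ consists of a tree path, a route in a copy of $B_j$, and a route in a copy of $A_j$. A route $P$ in $B_j$ has $3^j$ hard edges.

For each internal node of a binary tree traversed by $P$, put in $F_P$ the edge to the child that is not on $P$. In $A_j$ this selects $(1+2j/3)\log n_j$ edges, by induction. Hence $|F_P|\le2(j+1)\log n_j$.

**Lemma 15.** *Deleting $F_P$ and the hard edges of $P$ leaves the terminals of $B_j$ at distance at least $(2j+3)3^{j-2}$.*

*Proof.* Let $uv$ be the edge of $R_j$ on $P$. After $F_P$ is deleted, $u$ and $v$ are the only leaves that can be reached from the respective roots within the two selectors. Each is reached only by crossing one copy of each of $B_{j-1},\dots,B_0$.

A path between the terminals must therefore cross these $2j$ connectors and, in between, go from $u$ to $v$ without using $uv$. By induction and Lemma 14, its weight is at least
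$$3^{j-1}+2\sum_{i<j}(2i+3)3^{i-2}=3^{j-1}+2j\,3^{j-2}.\qquad∎$$

**Lemma 16.** *There is a distribution on the routes of $B_j$ that uses each hard edge with probability at most $32^{j+1}/(bn_j)$.*

*Proof.* Choose $uv$ uniformly in $R_j$, and choose the routes through the crossed connectors recursively. Let $\beta_j$ be the largest probability of a hard edge. Let $\alpha_j$ be the same quantity for a route to a uniformly random leaf of $A_j$.

By Lemma 14, each leaf is an endpoint of $uv$ with probability at most $32/n_j$. Therefore
$$\alpha_0=0,\qquad \beta_j\le\max\{4/(bn_j),\,32\alpha_j\},\qquad \alpha_{j+1}\le\max\{\alpha_j,\beta_j\}/n_j^2 .$$
Induction gives $\alpha_j\le32^j/(bn_j)$ and $\beta_j\le32^{j+1}/(bn_j)$. ∎

**Theorem 17.** *Let $n$ be sufficiently large, and let*
$$4\le k\le\frac{\log n}{6\log\log n},\qquad f\ge2\log k\log n,\qquad \sigma<\tfrac29(\log_3k-1).$$

*(a) There is an $n$-vertex graph all of whose $f$-EFT $\sigma$-ASPTs have more than $n^{1+1/k}$ edges.*

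*(b) If also $k\le\sqrt{\log n}$, every deterministic $f$-EFT $\sigma$-SSDO uses more than $n^{1+1/k}$ bits on some $n$-vertex graph.*

*Proof.* Choose $j$ with $3^j\le k/4<3^{j+1}$, and a power of two $b\in[n^{2/k},2n^{2/k})$. Then $|V(B_j)|\le n$, $|F_P|\le f$, and $\sigma<(2j+3)/9$.

Take $\lfloor n/|V(B_j)|\rfloor$ copies of $B_j$, identify one terminal of each with $s$, and pad with pendant vertices. Replace the zero weights by a sufficiently small positive number. Let $P$ be a random route in a uniformly random copy, ending at the terminal $t_P$. By Lemma 16, each hard edge is on $P$ with probability at most
$$\pi=\frac{4\cdot96^{j+1}}{bn}\le4k^5n^{-1-2/k}.$$

(a) Since $n^{1/k}\ge\log^6n>4k^5$, a subgraph with at most $n^{1+1/k}$ edges contains fewer than one hard edge of $P$ in expectation. So it contains no hard edge of some route $P$. By Lemma 15, its stretch for $F_P$ and $t_P$ exceeds $\sigma$.

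(b) Suppose that $S$ bits always suffice, and let $m$ be the number of hard edges. Consider the $2^m$ graphs obtained by keeping any subset of the hard edges. At least $2^{m-S-1}$ of them have the same encoding. Let $\xi\in\{0,1\}^m$ describe a uniformly random one of these, and let $\mathsf H$ denote entropy.

Put $L=3^j$. By Lemma 15, the query $(F_P,t_P)$ distinguishes graphs with all $L$ hard edges of $P$ from graphs with none. So the restriction $\xi_P$ omits one of its $2^L$ possible values, and $\mathsf H(\xi_P)\le L-2^{-L}$. Order the hard edges arbitrarily. As in Shearer's lemma, the chain rule gives
$$2^{-L}\le L-\mathsf H(\xi_P)\le\sum_{e\in P}\big(1-\mathsf H(\xi_e\mid\xi_{<e})\big),$$
where the sum is over the hard edges of $P$. Averaging over $P$ gives $2^{-L}\le\pi(m-\mathsf H(\xi))\le\pi(S+1)$.

Finally, $2^L\le2^{k/4}\le n^{1/(4k)}$. Hence $S+1\ge n^{1+7/(4k)}/(4k^5)$, which exceeds $n^{1+1/k}+1$ for large $n$. ∎

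For $\sqrt{\log n}<k\le\log n$, apply part (b) with $\sqrt{\log n}$ in place of $k$. This changes $\log k$ by at most a factor of 2, so the $\Omega(\log k)$ bound for oracles holds throughout.

## Appendix A: From One Scale to Arbitrary Weights

We prove Proposition 10. We may assume that $G$ is connected, and we write $d=d_G$.

For an integer $L$, a path of weight $x$ can be split greedily into at most $L$ *windows* of weight at most $x/L$, possibly single vertices, with one edge between consecutive windows.

The first lemma is a variant of a result in [15]. We include a proof because we need to count only costly edges.

**Lemma 18.** *There is a set $E_1$ of $N\Delta^{O(1)}$ costly edges such that any two vertices $x,y$ are joined by a walk of weight at most $17d(x,y)$ with at most $\beta=k^{O(1)}$ edges outside $E_0\cup E_1$.*

*Proof.* Break ties consistently, so that two shortest paths meet in a common subpath, if at all. Let $U_0$ be the set of active vertices, and let $a_i=\Delta^{(4/3)^i}$ and $b_i=\lceil2a_i\ln(n+1)\rceil$.

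If $|U_i|<b_i$, let $U_{i+1}=\emptyset$. Otherwise, random sampling gives a set $U_{i+1}\subseteq U_i$ of size at most $|U_i|/a_i$ that contains, for every vertex, one of its $b_i$ nearest vertices of $U_i$. Then $|U_i|a_i^3\le N\Delta^3$, so $U_i=\emptyset$ for some $i=O(\log k)$.

For each $i$, put in $E_1$ the costly edges of:

- a shortest-path forest rooted at $U_i$;
- the shortest paths between all $x,x'\in U_i$ with $d(x,x')<d(x,U_{i+1})/2$.

If two of the latter paths meet and the longer one is defined by $x,x'$, all four endpoints are closer to $x$ than $U_{i+1}$ is. So at most $|U_i|b_i^3$ pairs of these paths meet. Insert the paths one at a time. Each new costly edge either enters an active vertex on no earlier path, or enters some earlier path for the first time. Their union thus has at most $N+|U_i|b_i^3=N\Delta^{O(1)}$ costly edges.

Call $x,y$ *$i$-good* if they are joined by a walk of weight at most $17d(x,y)$ with fewer than $21^i$ edges outside $E_0\cup E_1$. We show by induction that, if they are not $i$-good, then $d(x,U_i)\le4d(x,y)$. For $U_i=\emptyset$ this proves the lemma. For $i=0$ it holds because their shortest path must contain a costly edge.

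For the inductive step, let $\delta=d(x,y)$, and split the shortest path into at most 20 windows of weight at most $\delta/20$. If the endpoints of every window are $i$-good, then $x,y$ are $(i+1)$-good. Otherwise, let $u$ be the start of the first bad window, let $u'$ be the end of the last one, and put $\mu=d(u,u')$.

By induction, the roots $z,z'\in U_i$ of $u,u'$ in the forest are within distance $4\min\{\mu,\delta/20\}$ of them. If $d(z,z')<d(z,U_{i+1})/2$, the walk through $u,z,z',u'$ lies in $E_0\cup E_1$ and has weight at most $17\mu$. Then $x,y$ are $(i+1)$-good. Otherwise,
$$d(x,U_{i+1})\le d(x,z)+2d(z,z')\le\tfrac65\delta+\tfrac{14}5\delta=4\delta.\qquad∎$$

Let $E_2$ be the set of $O(fN)$ edges given by Fact 2 with $\theta=\lceil\log n\rceil$. Put $E_0'=E_0\cup E_1\cup E_2$ and $h_0=2f\theta(\beta+1)$.

**Lemma 19.** *If $F$ is a fault set and $\delta=d_{G-F}(s,t)<\infty$, then $G-F$ has an $s$–$t$ walk of weight at most $87\delta$ with at most $h_0$ edges outside $E_0'$.*

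*Proof.* Split a shortest $s$–$t$ path of $G-F$ into at most $2f\theta$ windows of weight at most $\eta=\delta/(2f\theta)$. Replace each window by the walk of Lemma 18, if that walk avoids $F$.

Any other window starts within distance $17\eta$, in $G-F$, of an endpoint $z$ of a failed edge. The windows associated with the same $z$ start within distance $34\eta$ of one another along the shortest path. So their total weight is at most $35\eta$. In these windows, replace each edge outside $E_0'$ by a surviving path in $E_2$, at most $2\theta$ times heavier.

The total weight is at most $17\delta+2\theta\cdot2f\cdot35\eta=87\delta$, and at most $h_0$ edges lie outside $E_0'$. ∎

*Proof of Proposition 10.* Call two vertices *$x$-equivalent* if they are equal, or are joined by $f+1$ edge-disjoint paths of costly edges of weight at most $x$. By Menger's theorem this is an equivalence relation. Let $\mathrm{cl}(x)\le N$ be the number of classes of active vertices.

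For each integer power $R$ of two, build an instance $G_R$. Delete the edges heavier than $87R$, contract the $(R/n^2)$-equivalence classes, and drop loops. The free edges are those of $E_0'$. Set $\ell(e)=w(e)/(174R)$ on free edges, and $\ell(e)=w(e)/(174R)+1/(2h_0)$ on the others.

Apply Proposition 9 with $h=2h_0$ to obtain $H_R$. Let $H$ be the union of $E_0'$ and the edges of all the graphs $H_R$.

By Fact 2, the endpoints of an edge $e\notin E_0'$ are $w(e)$-equivalent. So every active vertex of $G_R$ is a class that merges with another one by threshold $87R$. Thus $G_R$ has at most $2(\mathrm{cl}(R/n^2)-\mathrm{cl}(87R))$ active vertices. These numbers sum to $O(N\log n)$ over all $R$, so $H$ has $N\Delta^{O(1)}$ costly edges.

Finally, let $R/2<d_{G-F}(s,t)\le R$. The walk of Lemma 19 has length at most 1 in $G_R-F$. Hence $H_R-F$ has a simple path of weight $O(R\log k)$ from the class of $s$ to that of $t$.

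Two vertices of one class remain connected in $G-F$ by costly edges of weight at most $R/n^2$. By Fact 2, they are also connected by such edges in $E_2\setminus F$, and so by a path of weight at most $R/n$. Undoing the contractions therefore adds at most $R$ to the weight. This gives $d_{H-F}(s,t)=O(\log k)\cdot d_{G-F}(s,t)$. ∎
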